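\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}

\newcounter{para}[subsection]
\newcommand{\para}{\medskip\noindent\stepcounter{para}{\bf\arabic{para}.}\ }
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\bf e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\boldsymbol\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\jB}{\mathscr B}
\newcommand{\jC}{\mathscr C}
\newcommand{\jD}{\mathscr D}
\newcommand{\jN}{\mathscr N}
\newcommand{\jP}{\mathscr P}
\newcommand{\jS}{\mathscr S}
\newcommand{\jT}{\mathscr T}
\newcommand{\jZ}{\mathscr Z}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A short proof of Arnold diffusion\\ for cusp-generic convex systems on $\A^3$}
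\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h$ be a $C^\kappa$ Tonelli function on $\R^3$, let $\e>\min h$, and let $O_1,\dots,O_m$ be open
sets meeting $h^{-1}(\e)$. We give a new proof of the following theorem, in the form stated by Marco:
for a cusp-generic small $f$, the Hamiltonian $h(r)+f(\theta,r)$ has an orbit which visits every
$\T^3\times O_i$. The proof works for all $\kappa\ge2$ and gives an orbit of energy $\e$.

We use only the basic facts of weak KAM theory, and construct no invariant cylinder. The resonances
are chosen after the direction of the perturbation, so that a single explicit model describes the
double resonances to be crossed. Along simple resonances, a non-crossing property makes the weak KAM
solutions Lipschitz in the cohomology class, and genericity follows from an elementary count of
dimensions.
\end{abstract}

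%=====================================================================
\section{The main results}

Throughout, $\T=\R/\Z$ and $\A^n=\T^n\times\R^n$, with coordinates $(\theta,r)$. Our purpose is to
reprove the main theorem of \cite{Mar1} from the classical results listed in the Appendix.

\para Arnold conjectured that in a typical nearly integrable system with at least three degrees of
freedom, some orbit joins any two prescribed regions of a connected energy level in action space
\cite{A64,A94}. For convex systems of finite smoothness on $\A^3$, Mather announced a positive answer
and introduced the relevant notion of genericity \cite{Mat04}. Proofs are due to Cheng \cite{C18}, to
Kaloshin and Zhang in the time-periodic setting \cite{KZ}, and to Marco \cite{Mar1}, whose argument
rests on \cite{Mar2} and \cite{GM}. Higher dimensions are studied in \cite{BKZ,CX}. A recent preprint
of Gulkanov \cite{G}, of about 600 pages, treats analytic systems with a generic integrable part and
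two open sets.

\para A Hamiltonian is \emph{Tonelli} when it is $C^2$, superlinear in $r$, and has positive definite
Hessian in $r$. Let $C_b^\kappa(\A^3)$ be the Banach space of $C^\kappa$ functions with bounded
derivatives of orders $0$ to $\kappa$, with norm $\|\ \|_\kappa$ and unit sphere $\jS^\kappa$. A
function $\beps_0:\jS^\kappa\to[0,+\infty[$ defines the generalized ball
$$
\jB^\kappa(\beps_0)=\{\eps u\mid u\in\jS^\kappa,\ 0<\eps<\beps_0(u)\}.
$$

\begin{thm}\label{thm1}
Let $\kappa\ge2$ be an integer, $h$ a $C^\kappa$ Tonelli function on $\R^3$, and $\e>\min h$. Let
$O_1,\dots,O_m$ be open subsets of $\R^3$ meeting $h^{-1}(\e)$. There is a lower semicontinuous
function $\beps_0$, positive on an open dense subset of $\jS^\kappa$, with the following property.
The perturbations $f\in\jB^\kappa(\beps_0)$ for which $h+f$ has an orbit meeting every
$\T^3\times O_i$ form an open dense subset of $\jB^\kappa(\beps_0)$. This remains true if the orbit is
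required to have energy $\e$.
\end{thm}

\para As in \cite{Mar1}, we first build a chain, and then perturb the system so that orbits can follow
it. Our chains consist of sets of cohomology classes. Such a set satisfies the \emph{gluing condition}
(G) when, roughly speaking, orbits pass freely between its classes. A \emph{channel} is a set of
classes along a simple resonance whose Aubry sets stay close to a $2$-torus in $\T^3$. Each member of
an \emph{admissible chain} is a channel or satisfies (G). The precise definitions are in
Section~\ref{sec:setting}.

\begin{thm}\label{thm2}
With the data of Theorem~\ref{thm1}, the following holds for a dense set of $u\in C_b^\kappa(\A^3)$.
If $\eps>0$ and $\|u'-u\|_\kappa$ are small enough, then $h+\eps u'$ has an admissible chain which
contains, for each $i$, a class whose pseudographs lie in $\T^3\times O_i$.
\end{thm}

\begin{thm}\label{thm3}
Let $H$ be a $C^\kappa$ Tonelli Hamiltonian on $\A^3$ with $H(\cdot,0)<\e$. For a residual set of
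potentials $g$ near $0$ in $C^\kappa(\T^3)$, every channel of $H-g$ at energy $\e$ satisfies
{\rm(G)}.
\end{thm}

\para The earlier proofs construct normally hyperbolic cylinders, follow them through bifurcations
and into generic double resonances, and study their invariant circles. Three devices replace this work.
\begin{itemize}
\item Only a dense set of directions $u$ is needed, so we prescribe the resonant part of $u$. There
are then no bifurcations, and only one type of double resonance.
\item The passage to small $\eps$ is made by compactness. The only normal form is a translation in
the fibres.
\item In a channel, minimizing half-orbits do not cross. This gives a Lipschitz dependence on the
class, whether or not the Aubry set is a torus, and a single mechanism then serves for all classes.
\end{itemize}

Many of the ingredients have antecedents. The variational method is Mather's \cite{Mat91,Mat93}.
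Condition (G) and Lemma~\ref{lem:window} are variants of Bernard's forcing relation between
pseudographs and of its mechanisms \cite{B08}. Lemma~\ref{lem:apriori} and the localization of Aubry
sets follow \cite{BKZ}. The idea of going round a double resonance slightly above the critical energy
is Cheng's \cite{C15}. Cheng and Yan \cite{CY} deduced genericity from the H\"older dependence of
barriers on a parameter. For twist maps, the ordering of weak KAM solutions and their Lipschitz
dependence are due to Arnaud and Zavidovique \cite{AZ}. Concavity with respect to the potential is the
tool of Ma\~n\'e \cite{Man} and of Bernard and Contreras \cite{BC}. Resonances chosen after a
trigonometric approximation, and ranked by strength, also appear in \cite{G}. No diffusion result from
these works is used below.

\para Section~\ref{sec:setting} contains the definitions and three general lemmas.
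Theorem~\ref{thm3} is proved in Section~\ref{sec:pert}. The members of the chain are constructed in
Section~\ref{sec:chains}, and Theorems~\ref{thm2} and~\ref{thm1} follow in Section~\ref{sec:proofs}.
The labels (A1)--(A6) refer to the Appendix.

%=====================================================================
\section{The setting}\label{sec:setting}

We translate the actions so that $h$ is minimal at $0$. We also cut off the perturbations outside a
large ball in $r$, which changes nothing at energies close to $\e$. Thus all our Hamiltonians $H$ are
Tonelli and satisfy $H(\cdot,0)<\e$. The definitions are given at energy $\e$, and apply equally to
nearby energies.

\subsection{Solutions, rays and pseudographs}

\para We lift the angles to $\R^3$. The \emph{length} of a curve is
$$
\ell(\gamma)=\int\max\{r\cdot\dot\gamma\mid H(\gamma,r)\le\e\}\,dt,
$$
and $d$ is the associated nonsymmetric distance. The geodesics are the projections of the orbits in
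$H^{-1}(\e)$, and we identify them with these orbits.

A \emph{subsolution} is a function $S$ such that $S(z')-S(z)\le d(z,z')$. A curve \emph{calibrates}
$S$ when the increments of $S$ along it are equal to the lengths. We say that $S$ has \emph{class}
$c\in\R^3$ when $S(\theta)-c\cdot\theta$ is $\Z^3$-periodic. A subsolution of class $c$ is a
\emph{backward solution} if every point is the end of a calibrating orbit defined on $]-\infty,0]$.
These orbits are its \emph{rays}. Their union is a compact subset $\cG(S)$ of
$H^{-1}(\e)\subset\A^3$, the \emph{pseudograph} of $S$. Forward solutions and their rays are defined
symmetrically.

Let $\alpha$ be Mather's function and $B=\{\alpha\le\e\}$. This is a convex body with $0$ in its
interior. For $c\in\partial B$, the Peierls barrier and the Aubry set are
$$
b_c(z,z')=\liminf_{\nu\in\Z^3,\ |\nu|\to\infty}\big(d(z,z'+\nu)-c\cdot\nu\big),
\qquad \cA_c=\{z\mid b_c(z,z)=0\}.
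$$
We call $c$ \emph{simple} when $b_c(a,a')+b_c(a',a)=0$ for all $a,a'\in\cA_c$. Equivalently, the
backward and forward solutions $S_c^-$ and $S_c^+$ of class $c$ are unique up to constants.

The letter $K$ always denotes a closed invariant subset of $H^{-1}(\e)$. We set
$$
\jC(K)=\{c\in\partial B\mid \cG(S)\subset K\text{ for some backward solution $S$ of class }c\}.
$$
This set is closed, by (A5).

\para Our first lemma locates the pseudographs of a nearly integrable system.

\begin{lemma}\label{lem:apriori}
Let $H=h+f$ with $\|f\|_2\le\eps$ small. Then $|\alpha-h|\le\eps$. If $S$ is a backward solution of
class $c$, at an energy close to $\e$, and if one of its rays ends at $(z,r)$, then
$$
S(z+z')\le S(z)+r\cdot z'+C\sqrt\eps\,|z'|^2\quad\text{for }|z'|\le1,
\qquad\text{and}\qquad |r-c|\le C\sqrt\eps .
$$
The symmetric statement holds for forward solutions.
\end{lemma}

\begin{proof}
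The first claim follows from the monotonicity of $\alpha$ with respect to $H$. On compact sets the
Lagrangian satisfies $L_{vv}=O(1)$ and $L_{\theta v},L_{\theta\theta}=O(\eps)$. Add $(1+t/T)z'$ to the
ray on $[-T,0]$, where $T=\eps^{-1/2}$. The action increases by at most
$r\cdot z'+C(T^{-1}+\eps T)|z'|^2$, which gives the first inequality. For the second one, let $\pm z'$
run through the canonical basis.
\end{proof}

\para The next two lemmas allow us to change the class.

\begin{lemma}\label{lem:segment}
Along an open segment contained in $\partial B$ the Aubry set is constant, and if one class is simple
then all are. In that case, if the segment is parallel to an integer vector $k$, then $\jC(K)$ either
contains it or is disjoint from it.
\end{lemma}

\begin{proof}
The barrier is concave in $c$. Hence the nonnegative function $b_c(a,a')+b_c(a',a)$ vanishes on the
whole segment as soon as it vanishes at one point, and both of its terms are then affine. This proves
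the first claim.

Write the segment as $c_s=c+sk$ and fix $a\in\cA_c$. For $z$ in a compact set,
$d(a,z+\nu)-c_s\cdot\nu$ is bounded below for each $s$. It therefore tends to $+\infty$ with
$|k\cdot\nu|$. Sorting the $\nu$ according to $j=k\cdot\nu$, we get a locally finite minimum
$$
b_{c_s}(a,z)=\min_{j\in\Z}\big(b^j(z)-sj\big),
$$
where the $b^j$ are Lipschitz or infinite. At a point $z\in\cA_c$ this expression is affine in $s$, so
the minimizing $j$ is unique and independent of $s$. Thus the solutions of any two classes $c_s$ have
the same differential near $\cA_c$. Each ray accumulates only on $\cA_c$, so its remote past is also a
ray of the other solution. We conclude by the invariance of $K$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $c\in\partial B$, let $S$ be a subsolution, and let $\Delta\subset\R^3$ be a compact cooriented
surface with boundary. Assume that:
\begin{itemize}
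\item[\rm(i)] each point of $\Delta$ is the end of an orbit segment in $K$ which calibrates $S$ and
is positively transverse to $\Delta$ at that point;
\item[\rm(ii)] for each forward solution $S^+$ of class $c$, the rays issued from $\Delta$ start
positively transverse to $\Delta$, and the minimum of $S-S^+$ on $\Delta$ is not attained on
$\partial\Delta$.
\end{itemize}
Then $c\in\jC(K)$. The same holds if $\Delta$ is invariant under some $\nu_0\in\Z^3$ and compact
modulo $\nu_0$, provided that $S(\cdot+\nu_0)=S+c\cdot\nu_0$ and that the plane $c+\nu_0^\perp$ meets
the interior of $B$.
\end{lemma}

\begin{proof}
Set $\nu_0=0$ in the first case. The function $S'=\min_{a\in\Delta}\big(S(a)+b_c(a,\cdot)\big)$ is a
backward solution of class $c$. By (A3), it is enough to show that $(z,dS'(z))\in K$ at each point $z$
of differentiability.

The last assumption and (A1) show that, in the definition of $b_c$, one may let $\nu$ tend to infinity
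modulo $\Z\nu_0$. Hence $S'(z)$ is the lower limit, for such $\nu$, of
$$
\min_{a\in\Delta}\big(S(a)+d(a,z+\nu)\big)-c\cdot\nu .
$$
Choose a sequence $\nu_j$ realizing it, with minimum points $a_j\to a$, and shortest geodesics
$\gamma_j$ from $a_j$ to $z+\nu_j$. Then $a$ minimizes $S-S^+$ on $\Delta$, where
$S^+=-b_c(\cdot,z)$. After extraction, the initial parts of the $\gamma_j$ converge to a ray of $S^+$.
Their final parts converge, modulo $\Z^3$, to the ray of $S'$ at $z$.

By (ii), for large $j$ the point $a_j$ is interior to $\Delta$ and $\gamma_j$ starts positively
transverse to $\Delta$. Compare the initial momentum of $\gamma_j$ with the final momentum of the
segment given by (i). By the first variation formula they agree on $T_{a_j}\Delta$. On the line of
covectors with this restriction, $H$ is strictly convex, so only one point has energy $\e$ and
positively transverse velocity. The two momenta are therefore equal. So $\gamma_j$ lies in $K$, and
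so does $(z,dS'(z))$.
\end{proof}

\subsection{Wall condition, gluing condition and admissible chains}

Let $k\in\Z^3$ be primitive and let $\Lambda=k^\perp\cap\Z^3$. A class $c$ is \emph{$k$-interior} if
$c+sk\in\partial B$ for all small $|s|$. We write $B_k$ for the projection of $B$ to the plane
$\R^3/\R k$.

\para {\bf The wall condition (W).} A class satisfies (W) for $k$ when it has an open neighborhood
$\jN$ in $\partial B$ with the following properties. There are a number $0<\rho<1/4$ and a continuous
function $\zeta$ on $\R^3$, with $\zeta(\theta+\nu)=\zeta(\theta)+k\cdot\nu$ for $\nu\in\Z^3$, such
that, for the \emph{walls} $U_j=\{|\zeta-j|<\rho\}$:
\begin{itemize}
\item[(W1)] each $c\in\jN$ is $k$-interior, and $B$ has a single supporting plane at $c$;
\item[(W2)] for $c\in\jN$, one has $\cA_c\subset\bigcup_{j\in\Z}U_j$, and all backward or forward rays
of class $c$ issued from $\ov{U_0}$ stay in $\{|\zeta|<1/4\}$;
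\item[(W3)] if $c,c'\in\jN$ have their midpoint in the interior of $B$, and if $S,S'$ are solutions of
these classes, both backward or both forward, then the oscillation of $S-S'$ on a compact subset of
$\ov{U_0}$ is at most $C|c-c'|$, with $C$ independent of $c,c',S,S'$.
\end{itemize}
Consider a connected subset of $\partial B_k$, each point of which is the projection of a class
satisfying (W) for $k$. The set of all $k$-interior classes above it is called a \emph{channel}.

\para {\bf The gluing condition (G).} A set $\jZ\subset\partial B$ satisfies (G) when, for every $K$,
either $\jZ\subset\jC(K)$ or $\jZ\cap\jC(K)=\emptyset$.

\para {\bf Admissible chains.} An \emph{admissible chain} is a finite sequence of subsets of
$\partial B$ in which consecutive members intersect, and each member is a channel or satisfies (G).

%=====================================================================
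\section{Perturbation of minimal crossings}\label{sec:pert}

A class is \emph{rational} if it is proportional to an integer vector. A \emph{rational arc} is the
intersection of $\partial B$ with the closed convex cone spanned by two independent integer vectors.

In \S\ref{ss:cross} and \S\ref{ss:pert} we assume that all rational classes in $\partial B$ are
simple. We fix a neighborhood $\jN$ as in (W), a rational arc $J\subset\jN$, and a point
$z_0\in U_0$. All solutions are normalized to vanish at $z_0$.

\subsection{Crossings between two walls}\label{ss:cross}

\begin{lemma}\label{lem:lip}
All classes in $J$ are simple, and $S_c^\pm$ depends continuously on $c\in J$. Moreover, $J$ is a
countable union of sets $J_n$ on which $c\mapsto S_c^\pm$ is Lipschitz for the uniform norm on any
compact subset of $\ov{U_0}\cup\ov{U_1}$.
\end{lemma}

\begin{proof}
The plane of $J$ cuts $\partial B$ along a convex curve. An open segment of this curve contains a
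rational class. By Lemma~\ref{lem:segment}, its classes are simple and have a common Aubry point $a$.
The functions $c\mapsto b_c(a,z)$ and $c\mapsto b_c(z,a)$ are concave on the segment, and uniformly
bounded for $z$ in a compact set. They are therefore uniformly Lipschitz on compact subsegments.

Suppose now that $c\in J$ lies in no open segment of the curve. By (W1) it is not a corner. So there
are classes $c'\to c$ whose midpoint with $c$ is interior to $B$. Comparing two solutions of class $c$
with a solution of class $c'$ by means of (W3), we see that they agree on $U_0$, hence on $\cA_c$. So
$c$ is simple. Continuity follows from (A5).

There are countably many maximal segments. Any two points of $J$ outside their closures have an
interior midpoint, so (W3) applies to them. The endpoints of the segments are taken as singletons.
Finally, $U_1$ is an integer translate of $U_0$.
\end{proof}

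A small potential $g\ge0$ is called \emph{exterior} if it vanishes where $\dist(\zeta,\Z)\le1/4$. The
length $\ell_g$ associated with $H-g$ satisfies $\ell_g\ge\ell$, with equality on $\{g=0\}$.

\begin{lemma}\label{lem:ext}
Let $g$ be exterior. For $H-g$, each $c\in J$ is still a simple class of $\partial B$, with the same
Aubry set. The values of $S_c^\pm$ on the sets $\ov{U_j}$ are unchanged, and so are the rays issued
from these sets.
\end{lemma}

\begin{proof}
Let $a,a'\in\cA_c$, and take geodesics of $H$ realizing the lower limit $b_c(a,a')$. If $z$ is a limit
modulo $\Z^3$ of points on them, then $b_c(z,z)\le b_c(a,a')+b_c(a',a)=0$. So these geodesics
eventually lie in the walls, where $g=0$. Since $B$ and $b_c$ can only increase, $c$ remains in
$\partial B$, and $\cA_c$ and the barrier between its points are unchanged.

A backward ray of $H$ ending at $z\in\ov{U_j}$ lies in $\{g=0\}$ and accumulates on $\cA_c$. So
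$b_c(a,z)$ is unchanged, and the ray remains a ray. Conversely, the new function $b_c(a,\cdot)$ lies
above the old one and agrees with it at $z$. Hence a new ray ending at $z$ calibrates the old function
too. The forward case is symmetric.
\end{proof}

For $c\in J$ and $g$ exterior, set
$$
\mu(c,g)=\inf\big\{S_c^-(z)+\ell_g(\gamma)-S_c^+(z')\ \big|\ \gamma\text{ joins }z\in\ov{U_0}
\text{ to }z'\in\ov{U_1}\big\}.
$$
A minimizing curve which meets $\ov{U_0}\cup\ov{U_1}$ only at its ends is called a \emph{crossing}.
The group $\Lambda$ acts on the crossings by translation.

Since the $S_c^\pm$ are subsolutions, passing to a subarc from $\ov{U_0}$ to $\ov{U_1}$ does not
increase the cost. We may thus keep to curves in $\{\rho\le\zeta\le1-\rho\}$. This set is compact
modulo $\Lambda$ and disjoint from $\cA_c$. There, the strict subsolution of (A4) bounds the cost from
below by $\ell(\gamma)/C-C$. This bound persists for nearby classes, so it is uniform on $J$.

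It follows that crossings exist and have uniformly bounded length. By Lemma~\ref{lem:lip}, \emph{the
function $\mu$ is continuous, and Lipschitz in $c\in J_n$ uniformly in $g$.} Note also that two
crossings with a common interior point coincide. Indeed, exchanging their halves gives two minimizers,
and these have no corner.

\subsection{A perturbative lemma and its consequence}\label{ss:pert}

\begin{lemma}\label{lem:two}
There are exterior potentials $g$, arbitrarily small in $C^\kappa$, for which every $c\in J$ has at
most two crossings modulo $\Lambda$.
\end{lemma}

\begin{proof}
Choose smooth functions $g_i\ge0$ on $\T^3$, with $\sum\|g_i\|_\kappa$ small, such that the sets
$\{g_i>0\}$ form a basis of the open set $\{\dist(\zeta,\Z)>1/4\}$. For $t\in[0,1]^{\mathbb N}$, write
$\mu(c,t)=\mu(c,\sum t_ig_i)$.

Suppose that there are three crossings at $(c,t)$, distinct modulo $\Lambda$. Their interiors have
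disjoint projections on $\T^3$. So, for suitable $i$ and $j$, the three vectors of time integrals
$v_\gamma=(\int_\gamma g_i,\int_\gamma g_j)$ have the form $(0,0)$, $(*,0)$, $(0,*)$, where the stars
are positive. Their convex hull contains a disc with rational center $v$ and rational radius
$\sigma>0$.

Let $t'$ differ from $t$ only in the coordinates $i$ and $j$. Length is the minimum of the action over
all parametrizations, so $\mu(c,t')\le\mu(c,t)+v_\gamma\cdot(t'-t)$ for each of the three crossings.
Therefore, for all such $t'$,
\begin{equation}\label{eq:corner}
\mu(c,t')\le\mu(c,t)+v\cdot(t'-t)-\sigma|t'-t| .
\end{equation}

Fix $i,j,v,\sigma$. The parameters $t$ for which some $c\in J$ has this property form a compact set.
Consider a section of this set in which only $t_i$ and $t_j$ vary. Let $t,t'$ be two points of the
section, with classes $c,c'$ in the same $J_n$. Adding their inequalities \eqref{eq:corner} gives
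$$
2\sigma|t'-t|\le\big(\mu(c,t)-\mu(c',t)\big)+\big(\mu(c',t')-\mu(c,t')\big)\le C_n|c-c'| .
$$
The section is thus a countable union of Lipschitz images of subsets of the convex arc $J$, and has
zero area. By Fubini's theorem the compact set has measure zero. As there are countably many choices
of $i,j,v,\sigma$, almost every $t$ is suitable.
\end{proof}

\begin{lemma}\label{lem:open}
For such a potential $g$, the arc $J$ satisfies {\rm(G)} for $H-g$.
\end{lemma}

\begin{proof}
We work with $H-g$, using Lemma~\ref{lem:ext}. Since $\jC(K)$ is closed, it is enough to show that it
contains a neighborhood of each $c\in J\cap\jC(K)$. Consider the subsolution
$$
S(z)=\inf\big\{S_c^-(z')+d(z',z)\mid z'\in\ov{U_0}\big\}.
$$
It satisfies $S-S_c^+\ge\mu$ on $\ov{U_1}$, where $\mu=\mu(c,g)$.

A geodesic which realizes this infimum lies in $K$. Indeed, the ray of $S_c^-$ at its origin $z'$
enters $U_0$ in the past, by (W2). From there, the concatenation of the ray and the geodesic again
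realizes the infimum, so it has no corner at $z'$.

Take a crossing and prolong it by a ray of $S_c^+$ up to a point of $U_1$. The resulting curve
$\gamma$ still has cost $\mu$, so it is a geodesic and calibrates $S$. Let $a\in U_1$ be an interior
point of $\gamma$, and let $\Delta\subset U_1$ be a small disc centered at $a$ and transverse to
$\gamma$.

Consider geodesics which almost realize $S(z)$, for $z$ close to $a$. Their limits calibrate $S$, so
their final momenta are close to $dS(a)$, by (A3). Followed backward, they stay close to the orbit of
$\gamma$, which enters $U_0$, and so they reach $\ov{U_0}$ in bounded time. Hence, for $z\in\Delta$,
the value $S(z)$ is realized by a geodesic $\gamma_z$ of bounded length, with final momentum close to
$dS(a)$. This gives condition (i) of Lemma~\ref{lem:window}.

If $S(z)-S_c^+(z)=\mu$, then $\gamma_z$ contains a crossing. Only finitely many crossings meet a
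bounded set. So, if $\Delta$ is small, $\gamma_z$ lies on the orbit of $\gamma$, and $z=a$. Thus $a$ is
the only minimum point of $S-S_c^+$ on $\Delta$. Moreover, the rays of $S_c^+$ issued from $\Delta$
start close to $\gamma$, by (A3). Hence condition (ii) holds for $c$. Since $c$ is simple, (A5) shows
that it holds for all nearby classes, and Lemma~\ref{lem:window} applies to them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}

We impose two residual conditions on $g$, in a small ball of the separable space $C^\kappa(\T^3)$.

\para For $\nu\in\Z^3\setminus\{0\}$, let $\lambda(g)>0$ be such that $\lambda(g)\nu\in\partial B$ for
$H-g$. By (A1), $\alpha$ is jointly convex in the class and the potential, so $\lambda$ is concave and
continuous. By (A6) it is G\^ateaux differentiable on a residual set. If $\mathfrak m$ is a minimizing
measure for $\lambda(g)\nu$, with rotation vector $w$, then $\nu\cdot w>0$ and, again by (A1),
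$$
\lambda(g')-\lambda(g)\le\frac1{\nu\cdot w}\int(g'-g)\,d\mathfrak m .
$$
At a point of differentiability, all minimizing measures therefore have the same projection on
$\T^3$, and the class is simple by (A2). Our first condition is that all rational classes be simple.

\para Fix a cone spanned by two integer vectors. Let $\jT$ be the set of potentials $g$ with the
following property: for any backward solutions $S,S'$ of $H-g$ with classes in the cone, $\cG(S')$ lies
in the closure of the orbit of $\cG(S)$. For $g\in\jT$, the corresponding rational arc satisfies (G).
The converse is true when all classes of the arc are simple.

By (A5), the requirement that every $\cG(S')$ lie in the open $1/n$-neighborhood of the orbit of every
$\cG(S)$ is open in $g$. So $\jT$ is a $G_\delta$ set, and $\ov{\jT}\setminus\jT$ is meager. Our second
condition is that $g$ avoid these countably many meager sets.

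\para Let $g$ satisfy both conditions. Let $c$ satisfy (W) for $H-g$, with neighborhood $\jN$. By
(W1), $\partial B$ is a cylinder parallel to $k$ near $c$. So some rational arc $J\subset\jN$ projects
onto a neighborhood in $\partial B_k$ of the projection of $c$. Lemmas~\ref{lem:lip}
to~\ref{lem:open}, applied to $H-g$, show that $g\in\ov{\jT}$ for the cone of $J$. Hence $g\in\jT$, and
$J$ satisfies (G). By Lemmas~\ref{lem:lip} and~\ref{lem:segment}, so does the set of all $k$-interior
classes above the projection of $J$. As the projection of a channel is connected, the theorem
follows. \qed

%=====================================================================
\section{Construction of admissible chains}\label{sec:chains}

\subsection{The planar models}

\para Endow the plane of $q=(x,y)$ with a constant Euclidean metric. Let $W\ge0$ be smooth and
$\Z^2$-periodic, and let $G(q,p)=\frac12|p|^2-W(q)$. We say that $W$ satisfies (H) at an energy
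$E\ge0$ if there is a smooth periodic graph $\gamma=\{y=Y(x)\}$ with two properties.
\begin{itemize}
\item[(H1)] There is a $C^1$ function $\phi$, with periodic differential and with gradient tangent to
$\gamma$, such that $D:=E-G(q,d\phi)$ is nonnegative and vanishes exactly on $\gamma+\Z^2$.
\item[(H2)] Near $\gamma$ there are smooth solutions $\phi^\pm$ of $G(q,d\phi^\pm)=E$, whose
differentials are periodic in $x$ and equal to $d\phi$ on $\gamma$. For each of them there are
coordinates $(\mathsf x,\mathsf y)$ in which $\gamma=\{\mathsf y=0\}$, the period is a translation of
$\mathsf x$, and
$$
\nabla\phi^\pm=\mathrm{const}\cdot\partial_{\mathsf x}\mp\lambda\mathsf y\,\partial_{\mathsf y}
+O(\mathsf y^2),\qquad\lambda>0 .
$$
\end{itemize}
The function $-\phi$ then has the same properties. When $E>0$, the curve $\gamma$ calibrates $\phi$.
So the two supporting lines of $\{\alpha_G\le E\}$ parallel to $dy$ pass through the classes
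$\pm[d\phi]$.

\para {\bf The straight model.} Suppose that $W$ vanishes exactly on the lines $y\in\Z$, and that near
them it depends only on $y$, with $W''(0)>0$. Then (H) holds for all $E\ge0$, with $Y=0$. Indeed, take
$\phi$ linear, with gradient of norm $\sqrt{2E}$ parallel to $\gamma$. Set
$\phi^\pm=\phi\mp|dy|^{-1}\big|\int_0^y\sqrt{2W}\big|$, and use orthogonal coordinates.

\para {\bf The kicked model.} Let $V(x)\ge0$ be smooth and $1$-periodic. Assume that it vanishes
exactly on $\Z$, and let $x_*\in\,]0,1[$ be a maximum point. Set $\tilde y=y-\beta(x-x_*)$, where
$\beta$ makes the level lines of $\tilde y$ orthogonal to those of $x$. Let $\chi\ge0$ be a smooth
function with integral $1$, even about $x_*$, whose support is a short interval $I$. Define periodic
functions by
\begin{equation}\label{eq:kick}
R=\chi(x)(1-\cos2\pi\tilde y)\quad\text{for }0\le x\le1,\qquad\qquad W=V+\delta R .
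\end{equation}
The mean of $R$ in $y$ is $\chi$. Its mean in $x$ is $1-\varkappa\cos2\pi y$, with $\varkappa>0$ when
$I$ is short.

\begin{lemma}\label{lem:model}
If $I$ is short enough, and then $\delta>0$ small enough, $W$ satisfies {\rm(H)} for all $E>0$.
\end{lemma}

\begin{proof}
The length at energy $E$ is proportional to $\int n\,|dq|$, where
$$
n^2=n_0^2+\delta'R,\qquad n_0^2=\frac{E+V}{E+\max V},\qquad\delta'=\frac{\delta}{E+\max V}.
$$
The constants $C$ below do not depend on $E$, $I$ or $\delta$, as long as $\delta$ is small in terms of
$\chi$. Let $\vartheta$ be the angle of a curve with $\nabla x$.

\vskip1mm\noindent\emph{The metric $n_0$.} Its geodesics have the first integral $n_0\sin\vartheta$.
Those for which it is less than $\min n_0$ in absolute value are graphs over $x$. Their mean slopes
take all real values, because $V(x)=O(x^2)$. So some of them form a foliation $y=Y_0(x)+\mathrm{const}$,
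with $Y_0$ periodic and $Y_0(x_*)=0$. Let $\vartheta_0(x)$ be its angle.

Evaluating the integral at a critical point of $Y_0$ gives $|n_0\sin\vartheta_0|\le s$, where $s<1$
depends only on the Euclidean metric. Since $n_0^2\ge V/\max V$, we have $n_0\ge(1+s)/2$ on a fixed
neighborhood $I_0$ of $x_*$. So $|Y_0'|+|\vartheta_0'|\le C$ on $I_0$.

\vskip1mm\noindent\emph{Localization of the shortest curves.} The form
$n_0\cos(\vartheta-\vartheta_0)|dq|$ is a closed $1$-form. Hence the $n$-length of a closed curve of
homology $(1,0)$ is a constant plus
\begin{equation}\label{eq:excess}
\int(n-n_0)\,|dq|+\int n_0\big(1-\cos(\vartheta-\vartheta_0)\big)|dq| .
\end{equation}
For the graph of $Y_0$ this is at most $C\delta'|I|^2$. So the same bound holds for any shortest
closed curve $\gamma$ in this homology class.

The curvature of $\gamma$ is bounded over $I_0$. The second term of \eqref{eq:excess} thus forces
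$\vartheta-\vartheta_0\to0$ over $I$ as $\delta\to0$, uniformly in $E$. So $\gamma$ passes over $I$
only from left to right, hence exactly once, and with slope at most $C$. The first term then shows
that, after an integer translation, $|\tilde y|\le C|I|\le1/8$ over $I$.

The rest of $\gamma$ is a geodesic of $n_0$. It is nowhere tangent to a line $x=\mathrm{const}$, since
it would otherwise, by symmetry, return to the side of $I$ from which it came. So $\gamma$ is a graph.

\vskip1mm\noindent\emph{Convexity.} The integrand for the length of a graph is a multiple of
$F=n\sqrt{1+a\tilde y'^2}$, with $a>0$ fixed. Over $I$, for $|\tilde y|\le1/8$ and bounded slopes,
$$
F_{yy}\ge\delta'\chi/C,\qquad|F_{yy'}|\le C\delta'\chi,\qquad F_{y'y'}\ge1/C .
$$
Outside $I$, we have $F_y=0$ and $F_{y'y'}>0$. So the Hessian of $F$ in $(y,y')$ is nonnegative, and
it is positive definite where $\chi>0$. The length is therefore strictly convex on the periodic graphs
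which satisfy these bounds. Hence $\gamma$ is unique modulo $\Z^2$, and nondegenerate.

\vskip1mm\noindent\emph{Proof of {\rm(H2)}.} Let $\eta$ be a nonzero complex Jacobi field along
$\gamma$, with conjugate momentum $P$. The derivative of $\mathrm{Re}(\bar\eta P)$ is the Hessian of
$F$ evaluated on $(\eta,\eta')$. So this quantity increases strictly over each period. It follows that
no Floquet multiplier has modulus $1$, and that $\eta P$ never vanishes for the two Floquet solutions.
The orbit is thus hyperbolic, and its local stable and unstable manifolds are graphs of closed forms
$d\phi^+$ and $d\phi^-$.

Parametrize $\gamma$ by time. The linearized flow of $\nabla\phi^\pm$ has a solution
$e^{\mp\lambda t}\mathbf n(t)$ with $\mathbf n$ periodic and transverse to $\gamma$. The required
coordinates are given by $q=\gamma(\mathsf x)+\mathsf y\,\mathbf n(\mathsf x)$.

\vskip1mm\noindent\emph{Proof of {\rm(H1)}.} Let $D_0\ge0$ be smooth, periodic and $C^2$-small, with
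zero set $\gamma+\Z^2$. For the potential $W-D_0$, the curve $\gamma$ is still a geodesic. By
uniqueness and nondegeneracy it is still the shortest in its class. By (A6) and (A1), some class of
energy $E$ for this potential takes the value $\ell(\gamma)$ on $(1,0)$. Let $\phi$ be a $C^1$
subsolution of this class, given by (A4). Then $\gamma$ calibrates $\phi$, and $G(q,d\phi)\le E-D_0$.
\end{proof}

\subsection{The choice of the direction $u$}\label{ss:u}

Let $\omega=\nabla h$. The map $\omega/|\omega|$ is a $C^1$ diffeomorphism from $h^{-1}(\e)$ onto the
unit sphere. It sends each resonance $\Gamma_k=\{r\in h^{-1}(\e)\mid k\cdot\omega(r)=0\}$ to a great
circle. Starting from any $u\in C_b^\kappa(\A^3)$, we make three arbitrarily small modifications.

\para Using Fej\'er sums and a cutoff, we make $u$ a trigonometric polynomial in $\theta$ for $r$ in a
large ball. Its modes are multiples of a finite list of pairwise independent primitive vectors.

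We append primitive vectors $k_1,\dots,k_m$ to the list, in such a way that $\Gamma_{k_i}$ meets $O_i$
and that $k_i$ lies in no line or plane spanned by earlier vectors. This is possible because the first
condition holds on a nonempty open set of directions.

A \emph{node} is a point $r_*\in\Gamma_{k_i}\cap\Gamma_{k'}$, where $k'$ precedes $k_i$ in the list. It
lies on no third resonance of the list. Choose small disjoint balls around the nodes, each meeting
only these two resonances. For each node, choose a cutoff $\varrho(r)\in[0,1]$ supported in its ball,
with $\varrho(r_*)=1$.

At a node we use the coordinates $x=k'\cdot\theta-x_0$ and $y=k_i\cdot\theta$ on the plane
$\R^3/\R\omega(r_*)$. Here $x_0=0$ if $k'$ is one of the $k_j$; otherwise $x_0$ is fixed in the next
paragraph. We give this plane the metric dual to the restriction of $D^2h(r_*)$ to
$\omega(r_*)^\perp$.

\para Suppose that $k'$ belongs to the initial list. The sum of the modes of $u(\cdot,r_*)$ in $\Z k'$
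is a function of $k'\cdot\theta$, and we let $x_0$ be a maximum point of it. We add to $u$ a small
positive multiple of $\varrho(r)\cos2\pi x$. The sum becomes $\mathrm{const}-V(x)$, where $V\ge0$
vanishes exactly on $\Z$.

\para For $i=1,\dots,m$ in turn, we subtract from $u$ the function
$$
\delta_i\Big[\big(1-\textstyle\sum\varrho\big)(1-\cos2\pi k_i\cdot\theta)+\sum\varrho\,R(x,y)\Big].
$$
The sums run over the nodes at which $k_i$ is the later vector. The kicks $R$, and then $\delta_i>0$,
are chosen so that Lemma~\ref{lem:model} holds at each of these nodes. When $k'=k_j$, the function $V$
is $\delta_j(1-\cos2\pi x)$.

\para The function $u$ is now fixed. Let $k$ be one of the $k_i$ and let $r_*\in\Gamma_k$. Then
$u(\cdot,r_*)$ is smooth and has the following properties, in which $M$ denotes a constant.
\begin{itemize}
\item[(U1)] The sum of its modes in $\Z k$ is $M-W(k\cdot\theta)$, where $W$ is a straight model. If
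$r_*$ is not a node, no other mode is orthogonal to $\omega(r_*)$.
\item[(U2)] If $r_*$ is a node, the sum of its modes orthogonal to $\omega(r_*)$ is $M-W$, where $W$
is a kicked model.
\end{itemize}
The first part of (U1) follows from the two means of $R$. For the second part, observe that a mode of
$R$ is orthogonal to the frequency of its node. If it is also orthogonal to the frequency at a nearby
point of $\Gamma_k$, it belongs to $\Z k$.

If $k$ is the earlier vector of a node, the potential in (U2) becomes a straight model when $x$ and $y$
are exchanged. So in all cases (H) holds, for every $E>0$, with $k\cdot\theta$ in the role of $y$.

\subsection{Rescaling}\label{ss:scale}

Consider sequences $\eps_n\to0$, $u_n\to u$, and $r_n\to r_*$ in $\Gamma_k$, in one of two cases:
\begin{itemize}
\item[(S)] $r_*$ is not a node, or $|r_n-r_*|/\sqrt{\eps_n}\to\infty$; we take $M$ and $W$ from (U1);
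\item[(D)] $r_n=r_*$ is a node; we take $M$ and $W$ from (U2).
\end{itemize}
Set $\Omega_n=\omega(r_n)/\sqrt{\eps_n}$ and $A=D^2h(r_*)$. The function $W$ is constant in the
direction $\Omega_n$. Every remaining mode $l$ of $u(\cdot,r_*)$ satisfies
$|l\cdot\Omega_n|\to\infty$, since distinct resonances are transverse.

Divide the corresponding Fourier coefficients by $-2\pi i\,l\cdot\Omega_n$, and truncate at an order
which tends to infinity slowly enough. We obtain functions $\psi_n\to0$ in $C^3(\T^3)$ such that
$\Omega_n\cdot d\psi_n+u(\cdot,r_*)\to M-W$ in $C^2$. Under the substitution
$r=r_n+\sqrt{\eps_n}\,(p+d\psi_n(\theta))$, the function $(h+\eps_nu_n-\e)/\eps_n$ becomes
\begin{equation}\label{eq:normal}
H_n=\Omega_n\cdot p+M+G(\theta,p)+o(1),\qquad G=\tfrac12Ap\cdot p-W(\theta).
\end{equation}
The remainder tends to $0$ in $C^2$ for bounded $p$. The restriction of $G$ to
$p\in\omega(r_*)^\perp$ is the planar model.

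In this scale, a class $c$ stands for the original class $r_n+\sqrt{\eps_n}\,c$, and the energy $\e$
becomes $0$. By Lemma~\ref{lem:apriori}, backward solutions of bounded class are equi-Lipschitz and
equi-semiconcave, and symmetrically for forward ones. For bounded $c$, the Mather function of $H_n$
satisfies
\begin{equation}\label{eq:alpha}
\alpha_n(c)=\Omega_n\cdot c+M+\alpha_G(c)+o(1).
\end{equation}
Indeed, the Lipschitz bounds allow us to neglect the remainder in \eqref{eq:normal}. By convexity, one
can then average the periodic part of a subsolution over the translations which preserve $W$. The same
averaging shows that on $\omega(r_*)^\perp$, the function $\alpha_G$ is that of the planar model.

\subsection{The gluing condition at a node}

For a node $r_*$ and $E_0>0$, with $M$ as in (U2), consider the plane
$$
\jP=\{c\mid\omega(r_*)\cdot(c-r_*)=-\eps(M+E_0)\}.
$$

\begin{lemma}\label{lem:glue}
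There is $E_0>0$ such that, for $H=h+\eps u'$ with $\eps$ and $\|u'-u\|_\kappa$ small, the plane
$\jP$ meets the interior of $B$ and the curve $\jP\cap\partial B$ satisfies {\rm(G)}.
\end{lemma}

\begin{proof}
\emph{The model at zero energy.} The metric $\sqrt{2W}|dq|$ vanishes on the lines $x\in\Z$. In the
strip $0\le x\le1$, let $d_0$ and $d_1$ be the distances to the two sides. Let $\ell_0$ be the width
of the strip for the metric $\sqrt{2V}|dq|$. By \eqref{eq:kick}, $d_0+d_1\ge\ell_0$, and inside the
strip equality holds exactly on the segments $\tilde y\in\Z$.

A subsolution is constant on each line $x\in\Z$. It follows that the zero set of the planar function
$\alpha_G$ is the segment $\{s\,dx\mid|s|\le\ell_0\}$. Since $W>0$ inside the strip, the rays of a
solution tend to its sides. So, up to constants, the backward solution of class $s\,dx$ and the
forward solution of class $s'dx$ are given in the strip by
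\begin{equation}\label{eq:limit}
S^-=\min(d_0,\,d_1+s),\qquad S^+=\max(-d_0,\,s'-d_1).
\end{equation}

\vskip1mm\noindent\emph{Passage to the limit.} We rescale as in case (D). The plane becomes
$\{\Omega_n\cdot c=-M-E_0\}$. For fixed $E_0$ and for $(\eps,u')$ close to $(0,u)$,
formula \eqref{eq:alpha} shows that a translate of the above segment by $O(\sqrt\eps)$ lies in $\jP$
and in the interior of $B$.

If the lemma is false, we can therefore find a sequence, with $E_0\to0$, for which this inclusion
holds but (G) fails. So there are sets $K_n$, and classes $c_n\in\jC(K_n)$ and $c'_n\notin\jC(K_n)$ on
the curves $\jP\cap\partial B$. These curves are bounded, by Lemma~\ref{lem:apriori} and the convexity
of $h$. By \eqref{eq:alpha} they accumulate only on the segment. Since they surround its translates,
they approach each of its points.

After extraction, $c_n\to s\,dx$ and $c'_n\to s'dx$. We may assume that $s+s'\ne0$. Otherwise, take
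classes $c''_n\to s''dx$ on the curves with $s''\ne\pm s$, and substitute them for $c_n$ or for $c'_n$,
according as they belong to $\jC(K_n)$ or not. Exchanging the two sides of the strip if necessary, we
assume that $s+s'>0$.

Let $S_n^-$ be a backward solution of class $c_n$ with pseudograph in $K_n$, and let $S_n^+$ be any
forward solution of class $c'_n$. The derivatives $\Omega_n\cdot dS_n^\pm$ are bounded, so the limits
of these functions are constant in the direction $\omega(r_*)$. Use test functions which are constant
in this rational direction for the periodic parts of the $S_n^\pm$. By \eqref{eq:normal}, the limits are
backward and forward viscosity solutions of the planar equation $G=0$. They are thus given by
\eqref{eq:limit}.

\vskip1mm\noindent\emph{The surface $\Delta$.} On the segment $\tilde y=0$, choose a point $a$ with
$$
\tfrac12(\ell_0-s')<d_0(a)<\tfrac12(\ell_0+s).
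$$
Near $a$ we have $S^--S^+=d_0+d_1-s'$. On a short arc through $a$ transverse to the segment, this
function has $a$ as its only minimum point. Let $\Delta$ be the preimage of this arc in $\R^3$. It is
invariant under a nonzero integer vector $\nu_0$ parallel to $\omega(r_*)$, and
$c_n\cdot\nu_0=c'_n\cdot\nu_0$.

For large $n$, the minimum of $S_n^--S_n^+$ on $\Delta$ is not attained on $\partial\Delta$. If the arc
is short, uniform semiconcavity shows that the momenta of the rays of $S_n^\pm$ at points of $\Delta$
are close to $dS^-(a)=dS^+(a)$. As $\Omega_n$ is tangent to $\Delta$, all these rays cross $\Delta$
transversely and in the same direction. Lemma~\ref{lem:window} gives $c'_n\in\jC(K_n)$, a
contradiction.
\end{proof}

We fix such an $E_0$ for each node. The \emph{cap} of the node is the part of $B$ where
$\omega(r_*)\cdot(c-r_*)>-\eps(M+E_0)$. It lies within $O(\sqrt\eps)$ of $r_*$.

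\subsection{The wall condition along a resonance}

\begin{lemma}\label{lem:wall}
Let $k$ be one of the $k_i$, and let $H=h+\eps u'$ with $\eps$ and $\|u'-u\|_\kappa$ small. Consider a
point of $\partial B_k$ outside the projections of the caps of the nodes of $\Gamma_k$. This point is
the projection of a class which satisfies {\rm(W)} for $k$.
\end{lemma}

\begin{proof}
Take sequences $\eps_n\to0$ and $u_n\to u$, and classes $c_n\in\partial B$ above such points. It is
enough to prove the conclusion along a subsequence.

\para {\bf The limit model.} The minimum of $\alpha$ on the line $c_n+\R k$ is $\e$, and
$\alpha=h+O(\eps_n)$. So this line passes within $O(\eps_n)$ of a point $r_n\in\Gamma_k$, and
$c_n-r_n=O(\sqrt{\eps_n})$. After extraction, either (S) holds, or $r_n$ is within $O(\sqrt{\eps_n})$
of a node. In the latter case we replace $r_n$ by the node, and (D) holds.

We now rescale, and assume that $c_n\to c_\infty$. By \eqref{eq:alpha}, $-\Omega_n\cdot c_n-M$ tends to
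$E:=\alpha_G(c_\infty)$, and $E$ is the minimum of $\alpha_G$ on the line $c_\infty+\R k$. In case (S)
this line contains $0$, and $E=0$. In case (D) it lies in $\omega(r_*)^\perp$ and supports
$\{\alpha_G\le E\}$, and $E\ge E_0$.

In both cases the line contains $[d\phi]$, for a function $\phi$ given by (H) at energy $E$, with
$y=k\cdot\theta$. Adding a fixed multiple of $k$ to $c_n$, we get $c_n\to[d\phi]$ and
$\alpha_n(c_n)\to0$. We regard $\phi$ and $D$ as functions on $\R^3$, and set
$$
\zeta=y-Y(x),\qquad\Sigma=\{\zeta\in\Z\}/\Z^3,\qquad X=A\,d\phi .
$$
So $\Sigma$ is a $2$-torus, to which $\Omega_n$ and $X$ are tangent. The estimates which follow are
uniform for $|c-c_n|<\eps_n$ and for all solutions $S$ of class $c$, taken at the energy
$\alpha_n(c)=o(1)$.

\para {\bf Confinement of the rays.} The function $v=S-\phi-(c-[d\phi])\cdot\theta$ is periodic, with
a uniform Lipschitz constant. By \eqref{eq:normal}, at its points of differentiability,
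\begin{equation}\label{eq:v}
(\Omega_n+X)\cdot dv+\tfrac12A\,dv\cdot dv=D+o(1).
\end{equation}

We first show that the oscillation of $v$ on $\Sigma$ tends to $0$. On $\Sigma$, the field
$\Omega_n+X$ is a constant combination of two fixed, independent, commuting fields. These are $X$ and
$\omega(r_*)$ in case (D), and two constant fields in case (S). Hence any two points of $\Sigma$ are
joined in a given time $T$ by a curve in $\Sigma$ with velocity $\Omega_n+X+O(1/T)$. Along this curve,
\eqref{eq:v} gives $\dot v\le C/T^2+o(1)$, after mollifying $v$. The oscillation is thus at most
$C/T+o(1)$, for every fixed $T$.

Along a calibrating orbit $(\theta,p)$, formulas \eqref{eq:normal} and \eqref{eq:v} give
$$
\dot v=\Theta+o(1),\qquad\text{where}\quad\Theta=D+\tfrac12A(p-d\phi)\cdot(p-d\phi).
$$
The function $\Theta$ is equicontinuous in time, because $\dot p$ and $\dot\theta-\Omega_n$ are bounded
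and $\Theta$ is constant in the direction $\Omega_n$. Choose $\sigma_n\to0$ such that
$\dot v\ge\Theta/2$ whenever $\Theta>\sigma_n$.

Consider an orbit of the Aubry set, or a ray issued from a point at distance $o(1)$ from $\Sigma$. A
maximal time interval on which $\Theta>\sigma_n$ is bounded, since $v$ is bounded. At both of its ends
the orbit is at distance $o(1)$ from $\Sigma$, so the integral of $\Theta$ over it is $o(1)$. At one
end at least, $\Theta=\sigma_n$. By equicontinuity,
\begin{equation}\label{eq:conf}
\Theta=o(1)\quad\text{uniformly along all these orbits and rays.}
\end{equation}
This proves (W2), for a suitable sequence $\rho_n\to0$.

In particular, the rotation vectors of the minimizing measures are orthogonal to $k$. By (A1),
$\alpha_n$ is constant in the direction $k$ on the ball $|c-c_n|<\eps_n$. So $c_n$ minimizes the convex
function $\alpha_n$ on its line, that is, $\alpha_n(c_n)=0$. We let $\jN$ be the intersection of this
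ball with $\partial B$. Its classes are $k$-interior.

\para {\bf Non-crossing.} Identify the model plane with a fixed plane $\Pi\subset\R^3$ transverse to
$\omega(r_*)$, and write $\theta=\tau\Omega_n+q$ with $q\in\Pi$. We take $\tau$ as the time. Solving
$H_n=0$ for its conjugate momentum $\Omega_n\cdot p$ gives a nonautonomous Hamiltonian on $T^*\Pi$. By
the implicit function theorem it tends to $M+G$ in $C^2$ with respect to $(q,p)$, for bounded $p$ and
uniformly in $\tau$. Its Lagrangian action is the length, up to a positive factor and boundary terms.

We treat backward rays; for forward rays, reverse the time and use $\phi^+$. Subtract $d\phi^-$ from
the momenta. Up to constants, the Hamiltonian and the Lagrangian become
\begin{equation}\label{eq:reduced}
\nabla\phi^-\cdot p+\tfrac12|p|^2+o(1)\qquad\text{and}\qquad
\tfrac12|\dot q-\nabla\phi^-|^2+o(1),
\end{equation}
with remainders small in $C^2$. We use the coordinates $(\mathsf x,\mathsf y)$ of (H2). By
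\eqref{eq:conf}, our orbits have $\mathsf y=o(1)$ and $p=o(1)$.

Consider two distinct orbits $q,q'$ of one of the following kinds:
\begin{itemize}
\item[(a)] two orbits of the Aubry set of one class in $\jN$;
\item[(b)] two backward rays, with classes in $\jN$, which end at the same point, at distance $o(1)$
from $\Sigma$; we count $\tau$ from that point.
\end{itemize}
Let $(\xi,\eta)=q'-q$ in these coordinates, and let $(P,Q)$ be the difference of the momenta.

\vskip1mm\noindent{\bf Claim.} \emph{In case {\rm(a)}, $\xi$ never vanishes. In case {\rm(b)},
$|Q(0)|\le|P(0)|$, and $\xi(\tau)P(0)<0$ for all $\tau<0$.}

\vskip1mm Here both orbits are lifted near $\{\zeta=0\}$. By the mean value theorem,
$$
\begin{array}{ll}
\dot\xi=a_{11}P+a_{12}Q+\cdots,\qquad&\dot P=\cdots,\\[2pt]
\dot\eta=\lambda\eta+a_{12}P+a_{22}Q+\cdots,\qquad&\dot Q=-\lambda Q+\cdots .
\end{array}
$$
The $a_{ij}(\tau)$ are bounded and $a_{11}\ge1/C$. The omitted terms are at most
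$\sigma(|\xi|+|\eta|+|P|+|Q|)$, with $\sigma\to0$ as $n\to\infty$. This holds even for large $\xi$,
since the estimates are uniform in $\mathsf x$.

Let $Z=b(|\xi|+|\eta|)+|P|$, with $b>0$ small and fixed. In the region $|Q|\ge\sigma^{1/2}Z$, the
quantity $|Q|$ grows in backward time at an exponential rate at least $2\lambda/3$. On the boundary of
this region, $Z$ grows in backward time at a rate at most $Cb+o(1)\le\lambda/3$. So the region is
backward invariant. As $Q$ is bounded, it is never entered:
\begin{equation}\label{eq:cone1}
|Q|\le\sigma^{1/2}Z .
\end{equation}

Now consider the region $|\eta|\ge C_1|P|+\sigma^{1/4}|\xi|$, with $C_1$ large and fixed. There,
\eqref{eq:cone1} shows that $|\eta|$ grows in forward time at a rate at least $\lambda/2$, while the
derivative of the right-hand side is $o(|\eta|)$. So this region is forward invariant. It is never
entered either, since $\eta$ is bounded in case (a) and $\eta(0)=0$ in case (b). Thus
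$$
|\eta|\le C_1|P|+\sigma^{1/4}|\xi|,\qquad\dot\xi=a_{11}P+o(|\xi|+|P|),\qquad\dot P=o(|\xi|+|P|).
$$

Suppose that $\xi(\tau_0)=0$. Then $P_0=P(\tau_0)$ is nonzero, since the orbits are distinct. For any
fixed $T$ and for $|\tau-\tau_0|\le T$, we obtain
\begin{equation}\label{eq:twist}
\dot\xi=(a_{11}+o(1))P_0,\qquad|\eta|\le2C_1|P_0| .
\end{equation}
In case (b), taking $\tau_0=0$ proves the Claim on $[-T,0]$. It remains to exclude a zero $\tau_0$ such
that both orbits are defined on $[\tau_0-T,\tau_0+T]$.

In this interval choose $\tau_1<\tau_0<\tau_2$ with $\xi(\tau_1)=-\xi(\tau_2)$ and
$\tau_2-\tau_1\ge T$. Write the two orbits as $\bar q\pm w/2$, where $w=(\xi,\eta)$. Set
$\hat w=(\xi(\tau_1),\hat\eta)$, where $\hat\eta$ vanishes on $[\tau_1+1,\tau_2-1]$, is affine on the
two remaining intervals, and has end values $\eta(\tau_1)$ and $-\eta(\tau_2)$. The curves
$\bar q\pm\hat w/2$ have the same origins as the two orbits, and their ends are exchanged.

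This exchange cannot decrease the total action on $[\tau_1,\tau_2]$. In case (a), the reason is that
both orbits calibrate the same solution. In case (b), both are shortest paths to the same point.

On the other hand, by \eqref{eq:reduced}, the Hessian of the Lagrangian near these curves is
uniformly comparable to $\dot\xi^2+(\dot\eta-\lambda\eta)^2$, up to a quadratic form which tends to
$0$. Expand the total action of each pair about twice the action of $\bar q$; the linear terms cancel.
By \eqref{eq:twist}, the excess is at least $(T/C-o(1))P_0^2$ for $w$, and at most $(C+o(1))P_0^2$ for
$\hat w$, with $C$ independent of $T$. For $T>C^2$ this is a contradiction, and the Claim is proved.

\para {\bf Proof of (W1).} Apply case (a) to typical orbits of two ergodic minimizing measures of a
class $c\in\jN$. The ratio $\xi(\tau)/\tau$ has the same limit at $+\infty$ and at $-\infty$. As $\xi$
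does not vanish, this limit is $0$. So the two rotation vectors are positively proportional. By (A1),
$B$ has a single supporting plane at $c$.

\para {\bf Proof of (W3).} Let $S,S'$ be backward solutions whose classes $c,c'\in\jN$ have an
interior midpoint. Let $z$ be a point with $|\mathsf y|<\sqrt{\rho_n}$ at which both are
differentiable; this region contains $\ov{U_0}$. Let $\gamma,\gamma'$ be their rays at $z$.

The length of $\gamma$ from $\gamma(\tau)$ to $z$ is $c\cdot(z-\gamma(\tau))+O(1)$. The lower bound of
(A1) for the midpoint therefore gives $(c-c')\cdot(z-\gamma(\tau))\to+\infty$ as $\tau\to-\infty$.
Adding the symmetric statement for $\gamma'$, we get
$$
(c-c')\cdot\big(\gamma'(\tau)-\gamma(\tau)\big)\to+\infty .
$$
Now $\gamma'-\gamma=\xi\,\mathbf v+O(1)$, for a fixed vector $\mathbf v$ spanning $\Pi\cap k^\perp$. So
the rays are distinct, and the sign of $\xi$ in the remote past does not depend on $z$.

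Set $F=S'-S$. By the Claim, $\partial_{\mathsf x}F=P(0)$ has a constant sign, and
$|\partial_{\mathsf y}F|\le|\partial_{\mathsf x}F|$. The reduced Hamilton--Jacobi equation then gives
$|\partial_\tau F|\le C|\partial_{\mathsf x}F|$. Hence, in the coordinates
$(\tau,\mathsf x,\mathsf y)$, the function $F$ is nondecreasing in all directions of a fixed open cone
around $\partial_{\mathsf x}$, or of the opposite cone.

Given a compact subset of $\ov{U_0}$, choose $\nu\in\Lambda$ at a bounded distance from $\R\mathbf v$,
and far enough in the appropriate direction. For all $z,z'$ in the compact set, the direction from $z$
to $z'+\nu$ is then in the cone. Therefore
$$
F(z)\le F(z'+\nu)=F(z')+(c'-c)\cdot\nu .
$$
Only two vectors $\nu$ are needed, one for each cone, so this is (W3).
\end{proof}

%=====================================================================
\section{Proofs of Theorem~\ref{thm2} and Theorem~\ref{thm1}}\label{sec:proofs}

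\subsection{Proof of Theorem~\ref{thm2}}

Let $u$ be as in \S\ref{ss:u}, and let $(\eps,u')$ be close enough to $(0,u)$ for
Lemmas~\ref{lem:glue} and~\ref{lem:wall} to hold. The planes $\jP$ of the nodes of $\Gamma_{k_i}$ are
parallel to $k_i$. So their caps cut out of the convex curve $\partial B_{k_i}$ finitely many open
arcs, with disjoint closures. By Lemma~\ref{lem:wall}, each complementary arc carries a channel.

The curve $\jP\cap\partial B$ of a node satisfies (G), and it meets all the channels which end at its
cap. Moreover, any two resonances $\Gamma_{k_i}$ meet at a node. So these channels and curves, listed
with repetitions, form an admissible chain.

Choose a point of $O_i\cap\Gamma_{k_i}$ which is not a node. As $\alpha=h+O(\eps)$, one of the
channels contains a class within $O(\sqrt\eps)$ of this point. By Lemma~\ref{lem:apriori}, its
pseudographs lie in $\T^3\times O_i$ when $\eps$ is small. \qed

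\subsection{Proof of Theorem~\ref{thm1}}

\para Let $\jD$ be the set of all $f$ for which $h+f$ has an orbit meeting every $\T^3\times O_i$. Let
$\jD_\e$ be the subset where this orbit can be taken of energy $\e$. By continuous dependence of
orbits, $\jD$ is open. So is the part of $\jD_\e$ in a ball $\|f\|_\kappa<\eps_*$ on which $\e$ is a
regular value of $h+f$.

\para Let $f=\eps u'$ be as in Theorem~\ref{thm2}; we show that $f\in\ov{\jD_\e}$. That theorem also
applies to $f-g$, for all small potentials $g$. Choose $g$ arbitrarily small and as in
Theorem~\ref{thm3}. All members of the chain of $H=h+f-g$ then satisfy (G), and hence so does their
union. Let $c_i$ be a class of the chain whose pseudographs lie in $\T^3\times O_i$.

Let $\mathcal O_j$ be the set of points of $H^{-1}(\e)$ whose orbit meets $\T^3\times O_i$ for all
$i\le j$, and let $K_j$ be its closure. Clearly $c_1\in\jC(K_1)$. If $c_j\in\jC(K_j)$, then
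$c_{j+1}\in\jC(K_j)$ by (G). The corresponding pseudograph lies in $K_j\cap(\T^3\times O_{j+1})$. This
set is contained in $K_{j+1}$, because $O_{j+1}$ is open. So $c_{j+1}\in\jC(K_{j+1})$. By induction
$\mathcal O_m$ is nonempty, that is, $f-g\in\jD_\e$.

\para For $u\in\jS^\kappa$, let $\beps_0(u)$ be the supremum of the numbers $a\in[0,\eps_*]$ with the
following property: $u$ has a neighborhood in $\jS^\kappa$ such that $\eps u'\in\ov{\jD_\e}$ for all
$u'$ in it and all $0<\eps<a$. This function is lower semicontinuous by construction, so
$\{\beps_0>0\}$ is open. The conclusion of Theorem~\ref{thm2} is unchanged when $u$ is multiplied by a
positive number, so this set is also dense. Finally, $\jB^\kappa(\beps_0)$ is open and contained in
$\ov{\jD_\e}$. Both $\jD_\e$ and $\jD$ therefore meet it in an open dense subset. \qed

%=====================================================================
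\appendix
\section{Weak KAM theory and two classical theorems}

Let $H$ be a Tonelli Hamiltonian on $\A^n$, with Lagrangian $L$, and assume $H(\cdot,0)<\e$. The
following facts can be found in \cite{Mat91,Man,CI,F}; statement (A4) is proved in \cite{FS}.

\begin{itemize}
\item[(A1)] The function $\alpha$ is convex and superlinear, and $\alpha(c)$ is the least energy
admitting a subsolution of class $c$. Also, $-\alpha(c)$ is the minimum of
$\int(L-c\cdot v)\,d\mathfrak m$ over closed probability measures. The minimizing measures are
invariant, their ergodic components are minimizing, and their rotation vectors form the
subdifferential of $\alpha$ at $c$.

The length of a curve is the minimum of $\int(L+\e)\,dt$ over its parametrizations. For $\nu\in\Z^n$,
one has $\max_{c\in B}c\cdot\nu=\lim_{j\to\infty}d(0,j\nu)/j$. If $c$ is interior to $B$, then
$d(z,z')-c\cdot(z'-z)\ge|z'-z|/C-C$ for some $C>0$.

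\item[(A2)] For $c\in\partial B$, the barrier $b_c$ is finite and Lipschitz, satisfies the triangle
inequality, and is nonnegative on the diagonal. The functions $b_c(z,\cdot)$ and $-b_c(\cdot,z)$ are
backward and forward solutions of class $c$. Every backward solution of class $c$ satisfies
$S=\min_{a\in\cA_c}(S(a)+b_c(a,\cdot))$, and symmetrically for forward ones.

The set $\cA_c$ is closed, nonempty and periodic. It is a union of complete orbits which calibrate
every subsolution of class $c$. Modulo $\Z^n$, rays accumulate only on $\cA_c$. The relation
$b_c(a,a')+b_c(a',a)=0$ is an equivalence on $\cA_c$, and each equivalence class is closed and carries
a minimizing measure.

\item[(A3)] The subsolutions are the Lipschitz functions with $H(\theta,dS)\le\e$ almost everywhere.
A subsolution is differentiable at the interior points of a calibrating curve. At a point of
differentiability, every calibrating curve through or issued from that point has momentum $dS$. The
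backward solutions are the viscosity solutions of $H(\theta,dS)=\e$ which have a class.

\item[(A4)] For $c\in\partial B$, there is a $C^1$ subsolution $S$ of class $c$ with
$H(\theta,dS)<\e$ outside $\cA_c$.

\item[(A5)] Let $H_j\to H$ locally in $C^2$, let $c_j\to c$, and let $S_j$ be backward (or forward)
solutions for these data. Up to constants, a subsequence converges locally uniformly to a solution $S$
of class $c$, and limits of rays are rays. Consequently $\cG(S_j)\to\cG(S)$ in the Hausdorff distance,
since by (A3) a ray of $S$ is the only one issued from each of its interior points.

\item[(A6)] \emph{Hedlund's theorem} \cite{H}: on a Riemannian $2$-torus, the iterates of a closed
curve which is shortest in its homology class are shortest in theirs.

\emph{Mazur's theorem} \cite{P}: a continuous concave function on an open convex subset of a separable
Banach space is G\^ateaux differentiable on a residual set.
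\end{itemize}

\end{document}
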